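\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\onevec}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}

\title{Simple Bipartite Ramanujan Graphs of All Degrees and All Sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for all $3\le m\le d$ there is a \emph{simple} $m$-regular bipartite Ramanujan graph on $2d$ vertices. Such a graph can be found deterministically in time $d^{O(1)}$, with its nontrivial eigenvalues at distance $\Omega(1/(\sqrt d\log d))$ below the Ramanujan bound. We also obtain simple biregular Ramanujan graphs of all feasible sizes. The proof analyzes a local search by edge switches, and has three parts:
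(1) a log-determinant potential in which auxiliary weights keep all effective resistances below the value they have in the infinite tree,
(2) an averaging argument showing that some switch lowers the potential whenever a weight is nonzero, and
(3) a quantitative form of this argument, propagated along two random walks, which remains effective below the Ramanujan bound.
\end{abstract}

\section{Introduction}

A regular graph is Ramanujan if its nontrivial eigenvalues lie in the spectrum of the infinite tree of the same degree. Marcus, Spielman and Srivastava \cite{IF4} proved that bipartite Ramanujan graphs exist for every degree and every even number of vertices. Their graphs are unions of independent perfect matchings, and so may have multiple edges. In this paper we remove the multiple edges, for every degree and size at which a simple regular bipartite graph exists. We also improve the eigenvalue bound by a polynomial margin and give an efficient construction.

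The argument does not use interlacing families or expected characteristic polynomials. It starts from an arbitrary graph with the right degrees and repeatedly exchanges the endpoints of two edges. Two features make this work. First, the potential is defined for every graph, however poor its expansion, and it controls pairs of vertices, which is what a switch acts on. Second, simplicity costs nothing: the switches that would create a multiple edge involve common neighbors, and discarding common neighbors only strengthens our main inequality.

\subsection{Summary of Results}

As in \cite{IF4}, the degree is called $m$ and each side of the bipartition has $d$ vertices. The \emph{trivial} eigenvalues of an $m$-regular bipartite graph are one copy each of $m$ and $-m$. The graph is \emph{Ramanujan} if all the others have absolute value at most $2\sqrt{m-1}$. Our main theorem is the following.

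\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $3\le m\le d$, let $\ell=\log d/\log m$, and let
\[
\epsilon(m,d)=c\,\max\left\{\frac{1}{\sqrt{d\,(m+\ell^2)}},\ \frac{m}{d\,\ell^2}\right\}.
\]
Then there is a simple $m$-regular bipartite graph on $2d$ vertices whose nontrivial eigenvalues are all less than
\[
\bigl(1-\epsilon(m,d)\bigr)\,2\sqrt{m-1}
\]
in absolute value. A deterministic algorithm finds such a graph in time polynomial in $d$, with an exponent independent of $m$.
\end{theorem}

The condition $m\le d$ is necessary for a simple graph. Every regular bipartite graph is a union of perfect matchings, so in this range Theorem \ref{thm:main} contains the main theorem of \cite{IF4}. The first term in the maximum puts the eigenvalues $\Omega(1/(\sqrt d\log d))$ below $2\sqrt{m-1}$. Using the first term for $m\le d^{1/3}$ and the second for $m\ge d^{1/3}$ also gives $\epsilon(m,d)=\Omega(d^{-2/3})$. Both estimates are uniform in $m$.

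Without the margin and the algorithm, the proof is very short, and it applies in two further settings. In the first, the two sides have different degrees.

\begin{theorem}\label{thm:biregular}
Let $m_1\ge 3$ and $m_2\ge 2$, and suppose that $d_1m_1=d_2m_2$ and $m_1\le d_2$. Then there is a simple bipartite graph with $d_1$ vertices of degree $m_1$ on one side and $d_2$ vertices of degree $m_2$ on the other, all of whose eigenvalues except one copy each of $\pm\sqrt{m_1m_2}$ are less than $\sqrt{m_1-1}+\sqrt{m_2-1}$ in absolute value.
\end{theorem}

In the second, there is no bipartition. This extends Theorem 1.2 of \cite{IF4} to simple graphs and to odd numbers of vertices.

\begin{theorem}\label{thm:onesided}
If $3\le m<n$ and $mn$ is even, then there is a simple $m$-regular graph on $n$ vertices with $\lambda_2<2\sqrt{m-1}$.
\end{theorem}

These results stop short of two natural goals. One is a non-bipartite Ramanujan graph for every pair $(m,n)$ in Theorem \ref{thm:onesided}. We do not control the least eigenvalue there, because a switch that improves the determinant attached to one end of the spectrum may worsen the one attached to the other. The other is the optimal margin. For fixed $m$, Friedman's form of the Alon--Boppana bound \cite{Fri93} limits the margin to $O(1/\log^2 d)$, and we do not claim that our exponent $1/2$ is best possible.

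\subsection{Related Work}

The first infinite families of Ramanujan graphs were the arithmetic ones of Lubotzky, Phillips and Sarnak \cite{LPS} and Margulis \cite{Mar}. Simple bipartite families of every degree were obtained from $2$-lifts in \cite{IF1}. Hall, Puder and Sawin \cite{HPS} extended this to lifts of every order, which gives simple bipartite Ramanujan graphs whenever $m$ divides $d$. In the multigraph model of \cite{IF4}, Cohen \cite{Coh} gave a polynomial time construction, and Gribinski and Marcus \cite{GM} treated biregular graphs in which the size of one side divides that of the other. Cohen and Maor \cite{CM} obtained a quantitative improvement below $2\sqrt{m-1}$, again for multigraphs. We know their result only from the account in \cite{OAI}, and so do not compare the two margins.

For fixed $m$, Huang, McKenzie and Yau \cite{HMY} proved that the extreme nontrivial eigenvalues of a random $m$-regular graph on $n$ vertices fluctuate on the scale $n^{-2/3}$, and that about $69\%$ of these graphs are Ramanujan. A deterministic construction of non-bipartite Ramanujan graphs for fixed $m$ and large even $n$, in polynomial time with an exponent that may depend on $m$, appears in \cite{OAI}. By taking double covers, one gets simple bipartite Ramanujan graphs when $md$ is even and $d$ is sufficiently large in terms of $m$. Theorem \ref{thm:main} has no such restrictions, and for fixed $m$ its margin is polynomially larger than the scale $d^{-2/3}$.

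Several of our ideas have precedents. Bounding quadratic forms of a resolvent goes back to the barrier method of Batson, Spielman and Srivastava \cite{BSS}. The closest work in spirit is that of Jadbabaie, Saberi and Sra \cite{JSS}, derandomized by Xu \cite{Xu}. They sign a given bipartite graph by deleting and reinserting vertices, with a determinant measuring progress and the diagonal of the inverse guiding the repairs. Switches are used to analyze extreme eigenvalues in \cite{HMY} and to repair them in \cite{OAI}. Finally, our optimality conditions are of the kind found by Kiefer and Wolfowitz \cite{KW} for $D$-optimal designs, where increasing a determinant by exchanges is a classical method \cite{Fed}.

\subsection{Outline of the Paper}

Section \ref{sec:prelim} describes switches and their effect on determinants. In Section \ref{sec:potential} we add to $xI-A$ the Laplacian of a set of auxiliary weights, chosen by a convex program, and take the value of the program as our potential. We show that for suitable $x$, all of the weights vanish at a graph of minimum potential. This is all that Theorems \ref{thm:biregular} and \ref{thm:onesided} require.

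In Section \ref{sec:stable} we take $x$ slightly below $2\sqrt{m-1}$. The weights need no longer vanish. However, a single nonzero weight forces the resistances to be nearly maximal on average, and this lets us remove the weights without losing positive definiteness. Section \ref{sec:ramanujan} chooses the parameters, gives the algorithm, and completes the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and Switches}

We treat two settings at once. In the \emph{bipartite} setting, the vertex set is a disjoint union of two \emph{classes} $V_1$ and $V_2$. We let $\cG$ be the set of simple bipartite graphs with these sides in which every vertex of $V_i$ has degree $m_i$. In the \emph{non-bipartite} setting there is a single class $V_1=V_2$, we have $m_1=m_2=m$, and $\cG$ is the set of all simple $m$-regular graphs on that class. We assume that $\cG$ is nonempty and that $m_1,m_2\ge2$, and we identify a graph with its adjacency matrix $A$.

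Let $\cV$ be the space of real vectors that sum to zero on each class, and let $\Pi$ be the orthogonal projection onto $\cV$. Every $A\in\cG$ preserves $\cV$, and its nontrivial eigenvalues are those of its restriction to $\cV$. In the bipartite setting they are symmetric about zero, as one sees by negating the coordinates in $V_2$.

A \emph{pair} is a set $\{u,u'\}$ of two distinct vertices in the same class. For a pair, let
\[
P=N(u)\setminus\bigl(N(u')\cup\{u'\}\bigr),\qquad P'=N(u')\setminus\bigl(N(u)\cup\{u\}\bigr),
\]
where $N(u)$ is the neighborhood of $u$. These sets are disjoint and have the same size, which we call $r$. The vector $a=e_u-e_{u'}$ lies in $\cV$ and satisfies
\begin{equation}\label{eqn:Aa}
Aa=\onevec_P-\onevec_{P'}-A_{uu'}\,a .
\end{equation}

\begin{definition}[Switch]
Given a pair $\{u,u'\}$ and vertices $v\in P$ and $v'\in P'$, the corresponding \emph{switch} deletes the edges $uv$ and $u'v'$ and inserts $uv'$ and $u'v$.
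\end{definition}

The four vertices are distinct and the inserted edges were absent, so the new graph is again in $\cG$. With $b=e_v-e_{v'}\in\cV$, its adjacency matrix is
\begin{equation}\label{eqn:switch}
A'=A-ab^T-ba^T .
\end{equation}

\subsection{Rank Two Updates}

\begin{lemma}\label{lem:ranktwo}
Let $M$ be positive definite with inverse $G$, and let $M'=M+ab^T+ba^T$. Then
\[
\frac{\det M'}{\det M}=(1+a^TGb)^2-(a^TGa)(b^TGb),
\]
and if this number is positive then $M'$ is positive definite.
\end{lemma}
\begin{proof}
The formula is the matrix determinant lemma. The quadratic forms of $M$ and $M'$ agree on $a^\perp$, so $M'$ has at most one eigenvalue that is not positive. If $\det M'>0$, it has none.
\end{proof}

\section{A Potential for Graphs}\label{sec:potential}

In this section we define the potential and analyze its minimizers. Fix numbers $x>0$ and $t_1,t_2>0$, with $t_1=t_2$ in the non-bipartite setting. For a pair in $V_i$ we write $t_{uu'}=t_i$. Given nonnegative weights $w=(w_{uu'})$ on the pairs, let
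\[
L=\sum_{\{u,u'\}}w_{uu'}(e_u-e_{u'})(e_u-e_{u'})^T,\qquad M=(xI+L-A)\big|_{\cV}.
\]

\begin{definition}[Potential]
The \emph{potential} of $A\in\cG$ is
\[
\Phi(A)=\min\Bigl\{\sum_{\{u,u'\}}t_{uu'}w_{uu'}-\log\det M\ :\ w\ge0,\ M\succ0\Bigr\}.
\]
\end{definition}

The main result of the section is the following.

\begin{theorem}[Minimizers]\label{thm:minimizer}
Suppose that
\begin{equation}\label{eqn:params}
\frac{xt_i-2}{m_i}\ \ge\ \sqrt{1+t_1t_2}-1\qquad\text{for } i=1,2.
\end{equation}
If $A$ minimizes $\Phi$ over $\cG$, then every nontrivial eigenvalue of $A$ is less than $x$.
\end{theorem}

We first check that $\Phi$ is well defined. The program is feasible, since equal large weights make $M$ positive definite. As $\log\det M$ grows at most logarithmically in $\sum w_{uu'}$, the objective tends to infinity with $\sum w_{uu'}$. It also tends to infinity when $w$ stays bounded and $M$ approaches a singular matrix. So the minimum is attained.

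From now on, $w$, $L$ and $M$ refer to a minimizer for the graph at hand. Let $G$ be the inverse of $M$, extended by zero on $\cV^\perp$. For $u,u'$ in the same class, define the \emph{resistance} and the \emph{weighted degree} by
\[
R(u,u')=(e_u-e_{u'})^TG(e_u-e_{u'}),\qquad \delta_u=\sum_v w_{uv}.
\]
We call a pair \emph{active} if its weight is positive.

\begin{lemma}[Resistances are capped]\label{lem:kkt}
Every pair satisfies $R(u,u')\le t_{uu'}$, with equality if it is active.
\end{lemma}
\begin{proof}
The partial derivative of the objective in $w_{uu'}$ is $t_{uu'}-R(u,u')$. At a minimizer it is nonnegative, and it is zero if $w_{uu'}>0$.
\end{proof}

For a switch with vectors $a$ and $b$ as in \eqref{eqn:switch}, put $\gamma=a^TGb$ and call
\[
(1+\gamma)^2-R(u,u')R(v,v')
\]
the \emph{ratio} of the switch.

\begin{lemma}[Switches with large ratio]\label{lem:ratio}
If a switch from $A$ to $A'$ has ratio $q>0$, then $\Phi(A')\le\Phi(A)-\log q$.
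\end{lemma}
\begin{proof}
Use the same weights for $A'$. This replaces $M$ by $M+ab^T+ba^T$, and Lemma \ref{lem:ranktwo} applies.
\end{proof}

To find a switch with large ratio, we average over $v$ and $v'$. For a pair $\{u,u'\}$, let
\[
\Gamma=a^TG(\onevec_P-\onevec_{P'}).
\]
If $\Gamma\ne0$ then $r\ge1$, and the average of $\gamma$ over $(v,v')\in P\times P'$ is $\Gamma/r$. The next lemma is the heart of the paper. It shows that the weights can only increase this average.

\begin{lemma}[The average switch]\label{lem:average}
Every pair $\{u,u'\}$ satisfies
\[
\Gamma\ \ge\ \Bigl(x+\frac{\delta_u+\delta_{u'}}2\Bigr)R(u,u')-2 .
\]
\end{lemma}
\begin{proof}
We have $A=xI+L-M$ on $\cV$, and $a^Ta=2$. So \eqref{eqn:Aa} gives
\[
\Gamma\ \ge\ a^TGAa\ =\ xR(u,u')+a^TGLa-2 .
\]
Now
\[
La=\sum_v w_{uv}(e_u-e_v)-\sum_v w_{u'v}(e_{u'}-e_v).
\]
If $w_{uv}>0$, then $R(u,v)\ge R(u',v)$ by Lemma \ref{lem:kkt}, and therefore
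\[
a^TG(e_u-e_v)=\tfrac12\bigl(R(u,u')+R(u,v)-R(u',v)\bigr)\ \ge\ \tfrac12R(u,u').
\]
In the same way, $-a^TG(e_{u'}-e_v)\ge\frac12R(u,u')$ whenever $w_{u'v}>0$. Summing gives $a^TGLa\ge\frac12(\delta_u+\delta_{u'})R(u,u')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimizer}]
Suppose that some pair $\{u,u'\}\subseteq V_i$ is active. Then $R(u,u')=t_i$ and $\delta_u>0$, so Lemma \ref{lem:average} and \eqref{eqn:params} give $\Gamma>xt_i-2>0$. Hence $1\le r\le m_i$, and some switch at this pair has
\[
\gamma\ \ge\ \frac{\Gamma}{r}\ >\ \frac{xt_i-2}{m_i}\ \ge\ \sqrt{1+t_1t_2}-1 .
\]
Its vertices $v$ and $v'$ lie in $V_{3-i}$, so $R(u,u')R(v,v')\le t_1t_2$. The ratio of this switch therefore exceeds $1$, and Lemma \ref{lem:ratio} contradicts the minimality of $A$. We conclude that $L=0$, so that $xI-A=M$ is positive definite on $\cV$.
\end{proof}

\section{Below the Ramanujan Bound}\label{sec:stable}

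In this section we prove a robust form of Theorem \ref{thm:minimizer}, in which $x$ is below the Ramanujan bound and $A$ need only be an approximate local minimum. We work in the bipartite setting with $|V_1|=|V_2|=d$ and $m_1=m_2=m\ge3$. Let
\begin{equation}\label{eqn:choice}
\rho=2\sqrt{m-1},\qquad x=(1-\epsilon)\rho,\qquad t_1=t_2=t=\frac{\rho}{m-2},\qquad s=\frac{m}{m-2},
\end{equation}
where $0<\epsilon\le10^{-3}$. Here $t$ is the limiting resistance between distant vertices of the $m$-regular tree at the spectral parameter $\rho$, but we only need the identities
\begin{equation}\label{eqn:ids}
1+t^2=s^2,\qquad \rho t=2s+2,\qquad 1+\frac{2s}{m}=s,\qquad \frac ts=\frac\rho m .
\end{equation}
Since $1<s\le3$, we have $\rho t\le4s$ and $\rho t\le8$.

\begin{definition}[Stability]
A graph is \emph{stable} if every switch has ratio at most $1+\epsilon t^2$.
\end{definition}

\begin{theorem}[Stable graphs]\label{thm:stable}
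There is an absolute constant $0<c_0\le10^{-3}$ such that if
\[
\epsilon\le c_0\max\left\{\frac{1}{\sqrt{d(m+\ell^2)}},\ \frac{m}{d\ell^2}\right\},
\]
then every nontrivial eigenvalue of a stable graph is less than $(1-\epsilon)\rho$ in absolute value.
\end{theorem}

For the rest of the section $A$ is stable, $W=A/m$, and $C$ denotes an absolute constant that may change from line to line. For $u,u'$ on the same side, define the \emph{slack}
\[
F(u,u')=1-R(u,u')/t .
\]
It lies in $[0,1]$, vanishes on active pairs, and equals $1$ when $u=u'$. If $y,y'\in\cV$ are supported on the same side, then expanding $R$ gives
\begin{equation}\label{eqn:bilinear}
\sum_{v,v'}y_v\,y'_{v'}\,F(v,v')=\frac2t\,y^TGy' .
\end{equation}

\subsection{Propagation of Small Slack}

We begin by showing that a pair with small slack passes this property on to its neighbors.

\begin{lemma}[One step]\label{lem:onestep}
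Suppose that $F=F(u,u')\le1/8$, and let $j=m-r$ be the number of common neighbors of $u$ and $u'$. Then $r\ge1$, and the average $\overline F$ of the slack over $P\times P'$ satisfies
\[
\overline F+\frac{\delta_u+\delta_{u'}}{\rho}+\frac{j}{2m}\ \le\ \frac{F+3\epsilon}{1-F}.
\]
\end{lemma}
\begin{proof}
Put $\eta=(\delta_u+\delta_{u'})/\rho$. Lemma \ref{lem:average} and \eqref{eqn:ids} give
\[
\Gamma\ \ge\ \rho t\Bigl(1-\epsilon+\frac\eta2\Bigr)(1-F)-2\ \ge\ 2s+\rho t\Bigl(\frac{(1-F)\eta}2-F-\epsilon\Bigr).
\]
As $\rho t\le4s$ and $F+\epsilon\le1/4$, we have $\Gamma\ge s$, and so $r\ge1$. Write $\Gamma/r=\Gamma/m+\Gamma j/(mr)$ and use $\rho t/m=t^2/s$ to obtain
\begin{equation}\label{eqn:lower}
1+\frac\Gamma r\ \ge\ s+\frac{t^2}{2s}\bigl((1-F)\eta-2F-2\epsilon\bigr)+\frac{sj}{m^2}.
\end{equation}
On the other hand, stability and the inequality $\sqrt{s^2+z}\le s+z/(2s)$ show that each switch at $\{u,u'\}$ satisfies
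\[
1+\gamma\ \le\ \sqrt{1+\epsilon t^2+t^2(1-F)\bigl(1-F(v,v')\bigr)}\ \le\ s+\frac{t^2}{2s}\bigl(\epsilon-F-(1-F)F(v,v')\bigr).
\]
Average this over $P\times P'$ and compare with \eqref{eqn:lower}. The result is
\[
(1-F)(\overline F+\eta)+\frac{2s^2j}{t^2m^2}\ \le\ F+3\epsilon .
\]
Since $2s^2/(t^2m^2)=2/\rho^2\ge1/(2m)$, dividing by $1-F$ proves the lemma.
\end{proof}

\begin{corollary}\label{cor:basic}
The following hold.
\begin{enumerate}
\item Every vertex has $\delta_v\le3\epsilon\rho$.
\item The nontrivial eigenvalues of $W$ have absolute value at most $m^{-1/25}$.
\item For all $v,v'$ on the same side, $|N(v)\cap N(v')|\le8m\,(F(v,v')+\epsilon)$.
\end{enumerate}
\end{corollary}
\begin{proof}
If $\delta_v>0$ then $v$ lies in an active pair, and Lemma \ref{lem:onestep} with $F=0$ gives (1). Consequently $\|L\|\le6\epsilon\rho$. Since $M\succ0$, the nontrivial eigenvalues of $A$ are at most
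\[
(1+5\epsilon)\rho\ \le\ 2.01\sqrt{m-1}\ \le\ m^{24/25}.
\]
The last inequality is checked directly for $m=3,4$, and follows from $m^{0.46}\ge2.01$ for $m\ge5$. By the symmetry of the spectrum, this proves (2). Part (3) is trivial if $F(v,v')>1/8$, and follows from Lemma \ref{lem:onestep} otherwise.
\end{proof}

Iterating Lemma \ref{lem:onestep} carries information from one active pair to the whole of its side.

\begin{lemma}[Many steps]\label{lem:manysteps}
Let $\{u,u'\}\subseteq V_i$ be active, and let $X_k$ and $X_k'$ be independent simple random walks started at $u$ and $u'$. Then
\begin{equation}\label{eqn:walk}
\E\,F(X_k,X_k')\le32k^2\epsilon\qquad\text{for all }k\ge2,
\end{equation}
and
\begin{equation}\label{eqn:mean}
F_i:=\frac1{d^2}\sum_{v,v'\in V_i}F(v,v')\ \le\ C\ell^2\epsilon .
\end{equation}
\end{lemma}
\begin{proof}
Fix $k\ge 2$, let $\theta=1/(4k)\le1/8$, and let $f=\min\{F,\theta\}$. We claim that for every $h\ge0$,
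\begin{equation}\label{eqn:recursion}
\E\bigl[f(X_{h+1},X_{h+1}')\,\big|\,X_h,X_h'\bigr]\ \le\ (1+2\theta)f(X_h,X_h')+4\epsilon .
\end{equation}
This is trivial if $F(X_h,X_h')>\theta$. Otherwise, apply Lemma \ref{lem:onestep} to the pair $\{X_h,X_h'\}$. The next position falls outside $P\times P'$ with probability at most $2j/m$, and is uniform on $P\times P'$ if it falls inside. So the left side of \eqref{eqn:recursion} is at most
\[
\overline F+\frac{2\theta j}{m}\ \le\ \frac{F+3\epsilon}{1-F}\ \le\ (1+2\theta)F+4\epsilon,
\]
which proves the claim. As $f(u,u')=0$, we get $\E f(X_k,X_k')\le4k\epsilon(1+2\theta)^k\le8k\epsilon$. Since $F\le f/\theta$, this gives \eqref{eqn:walk}.

Now let $k$ be the least even integer that is at least $50\ell$. By part (2) of Corollary \ref{cor:basic}, each of $X_k$ and $X_k'$ takes every value in $V_i$ with probability at least
\[
\frac1d-m^{-k/25}\ \ge\ \frac1d-\frac1{d^2}\ \ge\ \frac1{2d}.
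\]
Thus $F_i\le4\,\E F(X_k,X_k')\le128k^2\epsilon$.
\end{proof}

\subsection{Removing the Weights}

The bound \eqref{eqn:mean} concerns a typical vertex. To remove the weights, we need a similar bound at the vertices that carry them.

\begin{lemma}[Active rows]\label{lem:rows}
If $\{u,u'\}\subseteq V_i$ is active, then
\[
\frac1d\sum_{v\in V_i}\bigl(F(u,v)+F(u',v)\bigr)\ \le\ C(m+\ell^2)\epsilon .
\]
\end{lemma}
\begin{proof}
Let $g$ be the average of $G_{vv}$ over $v\in V_i$. The rows of $G$ sum to zero on $V_i$, so
\begin{equation}\label{eqn:rowR}
\frac1d\sum_{v\in V_i}R(u,v)=G_{uu}+g .
\end{equation}
Adding the same identity for $u'$, and using $F_i=1-2g/t$ and $R(u,u')=t$, we find
\[
\frac1d\sum_{v\in V_i}\bigl(F(u,v)+F(u',v)\bigr)=F_i-\frac{2G_{uu'}}t .
\]
By \eqref{eqn:mean}, it remains to show that $G_{uu'}\ge-Cm\epsilon t$.

Let $Q=(I-W^2)G(I-W^2)$. Applying \eqref{eqn:bilinear} to $y=(I-W^2)e_u$ and $y'=(I-W^2)e_{u'}$ gives
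\[
\frac2t\,Q_{uu'}=F(u,u')-\E F(u,X_2')-\E F(X_2,u')+\E F(X_2,X_2').
\]
Each walk is back at its start after two steps with probability $1/m$. As $F\ge0$, each of the two middle expectations is at most $m\,\E F(X_2,X_2')$. So \eqref{eqn:walk} gives
\begin{equation}\label{eqn:Qlower}
Q_{uu'}\ge-128m\epsilon t .
\end{equation}

We now compare $Q$ with $G$. Let $\nu=x/m$ and $H=LG/m$. From $(xI+L-A)G=\Pi$ we obtain
\[
(W-\nu I)G=H-\Pi/m,\qquad G(W-\nu I)=H^T-\Pi/m .
\]
Substitute $I-W^2=(1-\nu^2)I-(W+\nu I)(W-\nu I)$ on the left of $G$, and then on the right in the term that still contains $G$. This yields
\begin{equation}\label{eqn:Qexpand}
\begin{aligned}
Q={}&(1-\nu^2)^2G+\frac1m\,\Pi\,(W+\nu I)\bigl((2-\nu^2)I-W^2\bigr)\\
&-(1-\nu^2)H^T(W+\nu I)-(W+\nu I)H(I-W^2).
\end{aligned}
\end{equation}
Odd powers of $W$ exchange the two sides, so the $(u,u')$ entry of the second term is
\[
-\frac\nu m\Bigl(\frac{1-\nu^2}{d}+(W^2)_{uu'}\Bigr)\le0 .
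\]
For the last two terms, note that \eqref{eqn:rowR} holds at every vertex, with $g$ the average over its side. Hence every diagonal entry of $G$ is at most $t$, and as $G\succeq0$, every entry is at most $t$ in absolute value. The rows of $L$ have $1$-norm at most $6\epsilon\rho\le6\epsilon m$, so the entries of $H$ are at most $6\epsilon t$ in absolute value. The rows and columns of $W+\nu I$ and $I-W^2$ have $1$-norm at most $2$. The last two terms of \eqref{eqn:Qexpand} thus contribute at most $36\epsilon t$ to any entry. With \eqref{eqn:Qlower}, this gives
\[
(1-\nu^2)^2G_{uu'}\ \ge\ -(128m+36)\epsilon t .
\]
Finally, $1-\nu^2\ge1-\rho^2/m^2=(m-2)^2/m^2\ge1/9$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
It suffices to show that $M-L\succ0$ on $\cV$. This is clear if $L=0$, so suppose that there is an active pair, say in $V_i$.

First assume that $\epsilon\le c_0m/(d\ell^2)$. The average of $|N(v)\cap N(v')|$ over all $v,v'\in V_i$ is $m^2/d$. So part (3) of Corollary \ref{cor:basic} and \eqref{eqn:mean} give
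\[
\frac md\ \le\ 8(F_i+\epsilon)\ \le\ C\ell^2\epsilon\ \le\ Cc_0\,\frac md,
\]
which is a contradiction if $c_0$ is small enough.

Now assume that $\epsilon^2\le c_0^2/(d(m+\ell^2))$. Write $L=L_1+L_2$, where $L_i$ collects the pairs in $V_i$. Index the active pairs of $V_i$ by their vectors $a=e_u-e_{u'}$ and $b=e_v-e_{v'}$. The nonzero eigenvalues of $G^{1/2}L_iG^{1/2}$ are those of the matrix with entries $(a^TGb)\,w_b$, so they are bounded by the largest absolute row sum of that matrix. By \eqref{eqn:bilinear},
\[
|a^TGb|\ \le\ \frac t2\bigl(F(u,v)+F(u',v)+F(u,v')+F(u',v')\bigr).
\]
Using part (1) of Corollary \ref{cor:basic}, Lemma \ref{lem:rows} and $\rho t\le 8$, we obtain
\[
\sum_b|a^TGb|\,w_b\ \le\ \frac t2\sum_{v\in V_i}\delta_v\bigl(F(u,v)+F(u',v)\bigr)\ \le\ Cd(m+\ell^2)\epsilon^2\ \le\ Cc_0^2 .
\]
If $c_0$ is small enough, then $\|G^{1/2}L_iG^{1/2}\|<1/2$ for both values of $i$. Hence $\|G^{1/2}LG^{1/2}\|<1$, which says that $L\prec M$ on $\cV$.
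\end{proof}

\section{Ramanujan Graphs}\label{sec:ramanujan}

We now deduce the theorems of the introduction, starting with the two that need only Section \ref{sec:potential}.

\begin{proof}[Proof of Theorems \ref{thm:biregular} and \ref{thm:onesided}]
In the setting of Theorem \ref{thm:biregular}, the set $\cG$ is nonempty: join vertex $k\in\{0,\ldots,d_1-1\}$ to the vertices $km_1,\ldots,km_1+m_1-1$ modulo $d_2$. In the setting of Theorem \ref{thm:onesided}, it contains a circulant graph. In both cases, put $p_i=\sqrt{m_i-1}$, so that $p_1p_2>1$, and choose
\[
x=p_1+p_2,\qquad t_i=\frac{2p_i}{p_1p_2-1}.
\]
Then
\[
\frac{xt_i-2}{m_i}=\frac{2}{p_1p_2-1}=\sqrt{1+t_1t_2}-1 ,
\]
so \eqref{eqn:params} holds. By Theorem \ref{thm:minimizer}, any minimizer of $\Phi$ over the finite set $\cG$ has all of its nontrivial eigenvalues below $x$. In the bipartite setting, the symmetry of the spectrum bounds their absolute values as well.
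\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c=c_0/2$. Choose a rational $\epsilon$ with $O(\log d)$ bits between $\epsilon(m,d)$ and $2\epsilon(m,d)$, and use the parameters \eqref{eqn:choice}. Let $\tau=\epsilon t^2/2$. Since $4/m\le t^2\le8$, the number $\tau$ is at least inverse polynomial in $d$, and $\tau\le\log(1+\epsilon t^2)$. By Lemma \ref{lem:ratio}, a graph is stable if no switch lowers its potential by more than $\tau$. In particular a minimizer of $\Phi$ is stable, and Theorem \ref{thm:stable} proves the existence statement.

For the algorithm, we first bound the optimal weights of an arbitrary $A\in\cG$. Identity \eqref{eqn:rowR} does not use stability, and together with Lemma \ref{lem:kkt} it gives $\tr G\le2dt$. Hence $M\succeq I/(2dt)$. Lemma \ref{lem:kkt} also gives
\[
t\sum w_{uu'}=\tr(LG)=\dim\cV-x\tr G+\tr(AG)\ \le\ 2d+2dmt,
\]
so $\sum w_{uu'}\le4dm$ and $\|M\|\le10dm$. Comparing with the feasible point at which every weight is $m/d$, where $L=m\Pi$, we see that
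\begin{equation}\label{eqn:range}
-2d\log(10dm)\ \le\ \Phi(A)\ \le\ tmd .
\end{equation}

It also follows that $\Phi(A)$ is the minimum of its convex objective over the convex body
\[
\bigl\{w\ :\ 0\le w_{uu'}\le4dm,\ \ M\succeq I/(2dt)\bigr\}.
\]
This body has polynomial diameter and contains the cube in which every weight lies in $[2m/d,4m/d]$. The objective has polynomially bounded gradient on it, and both the objective and the constraints can be evaluated to any inverse polynomial accuracy in polynomial time. Under these conditions the ellipsoid method \cite[Section 4.3]{GLS} computes, deterministically and in polynomial time, a number $\widetilde\Phi(A)$ within $\tau/4$ of $\Phi(A)$.

Start from any graph in $\cG$. As long as one of the at most $2d^4$ switches lowers $\widetilde\Phi$ by at least $\tau/2$, perform it. By \eqref{eqn:range}, this stops after polynomially many steps. At that point no switch lowers $\Phi$ by more than $\tau$, so the graph is stable, and Theorem \ref{thm:stable} gives the required bound.
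\end{proof}

\begin{thebibliography}{MSS18}

\bibitem[BSS12]{BSS}
J.~Batson, D.~A. Spielman, and N.~Srivastava.
Twice-Ramanujan sparsifiers.
\emph{SIAM J. Comput.}, 41(6):1704--1721, 2012.

\bibitem[CM26]{CM}
Cohen and Maor, 2026. Theorem 1.2, as reported in Section 1.1 of \cite{OAI}.

\bibitem[Coh16]{Coh}
M.~B. Cohen.
Ramanujan graphs in polynomial time.
In \emph{Proc. 57th FOCS}, pages 276--281, 2016.

\bibitem[Fed72]{Fed}
V.~V. Fedorov.
\emph{Theory of Optimal Experiments}.
Academic Press, 1972.

\bibitem[Fri93]{Fri93}
J.~Friedman.
Some geometric aspects of graphs and their eigenfunctions.
\emph{Duke Math. J.}, 69(3):487--525, 1993.

\bibitem[GLS88]{GLS}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}.
Springer, 1988.

\bibitem[GM21]{GM}
A.~Gribinski and A.~W. Marcus.
Existence and polynomial time construction of biregular, bipartite Ramanujan graphs of all degrees.
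arXiv:2108.02534, 2021.

\bibitem[HMY24]{HMY}
J.~Huang, T.~McKenzie, and H.-T. Yau.
Ramanujan property and edge universality of random regular graphs.
arXiv:2412.20263, 2024.

\bibitem[HPS18]{HPS}
C.~Hall, D.~Puder, and W.~F. Sawin.
Ramanujan coverings of graphs.
\emph{Adv. Math.}, 323:367--410, 2018.

\bibitem[JSS26]{JSS}
A.~Jadbabaie, A.~Saberi, and S.~Sra.
Kadison--Singer partitions and Bilu--Linial graph signings in polynomial time.
arXiv:2609.23855, 2026.

\bibitem[KW60]{KW}
J.~Kiefer and J.~Wolfowitz.
The equivalence of two extremum problems.
\emph{Canad. J. Math.}, 12:363--366, 1960.

\bibitem[LPS88]{LPS}
A.~Lubotzky, R.~Phillips, and P.~Sarnak.
Ramanujan graphs.
\emph{Combinatorica}, 8(3):261--277, 1988.

\bibitem[Mar88]{Mar}
G.~A. Margulis.
Explicit group-theoretical constructions of combinatorial schemes and their application to the design of expanders and concentrators.
\emph{Probl. Inf. Transm.}, 24(1):39--46, 1988.

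\bibitem[MSS15]{IF1}
A.~W. Marcus, D.~A. Spielman, and N.~Srivastava.
Interlacing families I: Bipartite Ramanujan graphs of all degrees.
\emph{Ann. of Math.}, 182(1):307--325, 2015.

\bibitem[MSS18]{IF4}
A.~W. Marcus, D.~A. Spielman, and N.~Srivastava.
Interlacing families IV: Bipartite Ramanujan graphs of all sizes.
\emph{SIAM J. Comput.}, 47(6):2488--2509, 2018. arXiv:1505.08010.

\bibitem[Ope26]{OAI}
OpenAI.
Deterministic nonbipartite Ramanujan graphs in every fixed degree.
Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[Xu26]{Xu}
Z.~Xu.
A deterministic polynomial-time algorithm for the Bilu--Linial signing problem on bipartite graphs.
arXiv:2610.09972, 2026.

\end{thebibliography}

\end{document}
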